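\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\ppi}{\boldsymbol{\pi}}
\newcommand{\tX}{\widetilde X}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\N}{\mathrm N}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\Ta}{Ta}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
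\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Hodge Classes on Hilbert Modular Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Hilbert modular variety of any dimension and level has at most as many Hodge classes as Tate classes, so that the Tate conjecture for it implies the Hodge conjecture. For a large class of fields and levels, including level one over every totally real field of squarefree discriminant, we deduce the Hodge conjecture unconditionally in all codimensions. Under further hypotheses we obtain the generalized Hodge conjecture. The proof uses periods over toric cycles to move an unexpected Hodge class to a surface.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

Let $Y$ be a smooth projective variety over $\Qb\subset\C$. Write $\Hdg^i(Y)$ for the rational classes of type $(i,i)$. Write $\Ta^i(Y)$ for the classes in $H^{2i}(Y,\Q_\ell(i))$ that are fixed by an open subgroup of $\Gal(\Qb/\Q)$. The conjectures of Hodge and Tate say that algebraic cycles span these spaces. The generalized Hodge conjecture says that a rational Hodge substructure of $H^k(Y,\Q)$ with only types $(p,q)$, $p,q\geq c$, is supported in codimension $c$.

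On a Shimura variety the two spaces are not equally accessible. Tate classes can be counted from Galois representations. Hodge classes depend on the position of the rational structure, and hence on transcendental periods. Even when there is no Tate class at all, one has to rule out an accidental relation among the periods.

Hilbert modular varieties are the basic example. For surfaces, the Hodge conjecture is the theorem of Lefschetz. The Tate conjecture for them is due to Harder, Langlands and Rapoport \cite{HLR}, Klingenberg \cite{Kl}, and Murty and Ramakrishnan \cite{MR}. Ramakrishnan \cite{Ra} gave evidence for both conjectures on fourfolds over Galois quartic fields, and Getz and Hahn \cite{GH} studied Tate classes in higher dimension. In this paper we bound the Hodge classes in every dimension.

Let $F$ be a totally real field of degree $d\geq3$, and let $U\subset\GL_2(\A_{F,f})$ be a compact open subgroup. Let $X_U$ be the Hilbert modular variety of level $U$. For neat $U$, let $\tX_U$ be a smooth projective toroidal compactification whose boundary has simple normal crossings. For general $U$, let $\tX_U$ be the quotient of an equivariant compactification of this kind at a neat normal level. We call $U$ \emph{semistable} if it contains an Iwahori subgroup of $\SL_2(F_w)$ for every finite place $w$. We also use the following condition.
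\begin{itemize}
\item[(U)] Above every rational prime there is a place $w$ of $F$, unramified over $\Q$, with $\SL_2(\OO_w)\subset U$.
\end{itemize}

\begin{theorem}\label{main}\leavevmode
\begin{itemize}
\item[(1)] For all $F$, $U$ and $i$ we have $\dim\Hdg^i(\tX_U)\leq\dim\Ta^i(\tX_U)$. Hence the Tate conjecture for $\tX_U$ implies the Hodge conjecture for $\tX_U$.
\item[(2)] Suppose that \emph{(U)} holds and that $\Gal(\Qb/\Q)$ is $3$-transitive on the embeddings of $F$. Then the Hodge and Tate conjectures hold for $\tX_U$.
\item[(3)] Suppose that \emph{(U)} holds, that $U$ is semistable, and that $F$ has a unit of norm $-1$. Suppose that no subfield of $F$ other than $\Q$ has even index $\geq4$; this is automatic if $d$ is twice a prime. Then the Hodge and Tate conjectures hold for $\tX_U$.
\item[(4)] If in \emph{(3)} the only subfields of $F$ are $\Q$ and $F$, then the generalized Hodge conjecture holds for $\tX_U$.
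\end{itemize}
\end{theorem}

A field of degree $d\geq 3$ and squarefree discriminant has Galois group $S_d$, and has an unramified place above every prime. By Chevalley's congruence theorem for units, $\SL_2(\OO_F)\backslash\mathfrak H^d$ is a component of $X_U$ for some $U\supset\SL_2(\widehat\OO_F)$. This gives the following case.

\begin{corollary}
If $F$ has squarefree discriminant, the Hodge conjecture holds for the compactification of $\SL_2(\OO_F)\backslash\mathfrak H^d$. If $F$ also has a unit of norm $-1$, as it does for odd $d$, the generalized Hodge conjecture holds.
\end{corollary}

\begin{remark}
We do not prove the Hodge conjecture for every pair $(F,U)$. The cases left over come from CM forms and from forms that descend, up to twist, to a subfield of even index $\geq4$. For these, Part (1) reduces the problem to the Tate conjecture. Part (1) compares dimensions; it does not assert that Hodge classes are absolute.
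\end{remark}

A cusp form $\pi$ of parallel weight two, with any central character $\omega$, contributes to the middle cohomology a space $M(\pi)$ of dimension $2^d$. To each real place $v$ belongs a conjugate $V_v$ of the Galois representation of $\pi$ (see Section~\ref{notation}). Theorem~\ref{main} comes from the following statement about a single form.

\begin{theorem}\label{single}\leavevmode
\begin{itemize}
\item[(1)] If $d$ is even, then $\dim\Hdg M(\pi)\leq\dim\Ta M(\pi)$.
\item[(2)] Suppose that $\pi$ is not CM, and that $d$ is even or $\omega_w(-1)=1$ for all $w$. If no two of the $V_v$ become isomorphic on an open subgroup, then the Hodge group acts irreducibly on $M(\pi)$.
\end{itemize}
\end{theorem}

CM forms are handled by a theorem of Blasius. For the other forms the proof has three steps.
\begin{itemize}
\item[Step 1.] We pair $\pi$ with compact toric cycles on quaternionic Shimura varieties. Waldspurger's formula, divided by Poincar\'e duality, expresses a \emph{ratio} of two Betti periods by a central $L$-value. No square root has to be taken.

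\item[Step 2.] We relate this $L$-value to the periods of $M(\pi)$. A direct comparison would need two central values to be nonzero at once. We avoid this by using Artin representations that are induced from several quadratic fields. It follows that $M(\pi)$ is a tensor product of two-dimensional pieces $H_v$.

\item[Step 3.] If the Hodge group is smaller than expected, then either two of the $H_v$ are isomorphic or one of them has extra endomorphisms. Step 1 turns each of these into a rational $(1,1)$-class on an auxiliary surface. That class is a divisor, so it is visible in the Galois representation.
\end{itemize}

The tensor decomposition in Step 2 is predicted by Oda's period conjecture \cite{Od}. Factorizations of periods up to algebraic numbers were studied by Shimura, Harris \cite{Ha} and Yoshida \cite{Yo}. Relations of that kind are not enough here, because changing a period by a square root can destroy a Hodge class. Guitart and Molina \cite{GM} used Waldspurger's formula to relate quaternionic periods to $L$-values and to obtain evidence for Oda's conjecture. Feeding period relations into the theorem of Lefschetz is an idea of \cite{Od} and \cite{MR}. The passage between the quadratic fields of a dihedral representation appears in the work of Darmon, Rotger and Zhao \cite{DRZ}.

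\section{Notations}\label{notation}

Let $I$ be the set of real places of $F$, and $D_F$ its discriminant. For a quadratic extension $K/F$, let $\kappa_K$ be its character, $\N$ its norm, and $\pi_K$ the base change of $\pi$. We write $\ppi=3.14\ldots$. All $L$-functions are taken without archimedean factors.

\subsection{Coefficients}
Let $\E$ be an algebraic closure of $\Q$, used only as a field of coefficients. Periods and $L$-values will be families $x=(x_\sigma)$ of complex numbers indexed by the embeddings $\sigma:\E\to\C$. We write
\[
x\sim y\quad\text{if there is $a\in\E^\times$ with $x_\sigma=\sigma(a)y_\sigma$ for all $\sigma$.}
\]
A complex number is regarded as a constant family. Note that the constant family $\sqrt2$ is not equivalent to $1$.

Unless otherwise stated, Hecke characters have finite order and values in $\E$. The \emph{sign} of $\chi$ is the vector of the values $\chi_v(-1)$ at the real places. Let $G(\chi)$ be the family of Gauss sums of the characters $\sigma\circ\chi$. The Galois action on a Gauss sum depends only on the restriction of the character to $\widehat\Z^\times$. Hence
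\begin{equation}\label{gauss}
G(\chi\chi')\sim G(\chi)G(\chi'),\qquad G(\chi)\sim G(\chi|_k)
\end{equation}
for every subfield $k$ of the ground field.

By a \emph{form} over a number field $k$ we mean a family $\Pi=(\Pi^\sigma)$ of cuspidal representations of $\GL_2(\A_k)$, cohomological for trivial coefficients, whose finite parts come from one representation $\Pi_f$ over $\E$. Put $L(\Pi)=(L(\frac12,\Pi^\sigma))_\sigma$. Throughout, $\pi$ is a form over $F$. Its central character $\omega$ is totally even.

\subsection{Cohomology and periods}\label{periods}
Let $B$ be a quaternion algebra over $F$ to which $\pi$ transfers. Suppose that the set $\delta\subset I$ of its split real places is nonempty. Let $X^B$ be the Shimura variety of $B^\times$, in the limit over all levels, and put
\[
M^B(\pi)=\Hom_{B^\times(\A_f)}\big(\pi^B_f,H^{|\delta|}(X^B,\E)\big).
\]
For $v\in\delta$, conjugation of the variable $z_v\in\C\setminus\R$ gives an involution $w_v$ of this space. For each $\eta\in\{\pm1\}^\delta$ the joint eigenspace is a line $\E e^\eta$.

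Let $\Omega_\sigma$ span the holomorphic line of $M^B(\pi)\otimes_\sigma\C$. For $J\subset\delta$ put $w_J=\prod_{v\in J}w_v$ and $\eta(J)=\prod_{v\in J}\eta_v$. The vectors $w_J\Omega_\sigma$ form a basis, and $w_J\Omega_\sigma$ has type $(|\delta|-|J|,|J|)$. Define the periods $c_B^\eta=c_B^\eta(\pi)$ by
\begin{equation}\label{defperiod}
\Omega^\eta_\sigma:=\sum_{J\subset\delta}\eta(J)\,w_J\Omega_\sigma=c^\eta_{B,\sigma}\,e^\eta.
\end{equation}
Their ratios are well defined up to $\sim$. Poincar\'e duality pairs $M^B(\pi)$ with $M^B(\pi^\vee)$ over $\E$. Since $w_v$ reverses orientation,
\begin{equation}\label{duality}
c_B^{-\eta}(\pi)\,c_B^{\eta}(\pi^\vee)\sim\langle\Omega,w_\delta\Omega^\vee\rangle .
\end{equation}

When $B$ is split we write $M(\pi)$ and $c^\epsilon$, with $\epsilon\in\{\pm1\}^I$. We then normalize $\Omega_\sigma$ so that it sends a fixed new vector of $\pi_f$ to $(2\ppi i)^df^\sigma(z)\,dz$, where $f^\sigma$ is the normalized newform.

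\subsection{Galois representations}\label{galois}
Fix an embedding $\E\to\Qb_\ell$, and let $V$ be the two-dimensional Galois representation of $\pi$ \cite{Ca,Ta}. At a place where $\pi$ is unramified, $V$ is unramified, or crystalline if the place divides $\ell$ \cite{Sk}. If $\pi$ is not CM, the image of every open subgroup is Zariski dense in $\GL_2$.

Each $v\in I$ is an embedding $F\to\Qb$. It turns $V$ into a representation $V_v$ of $\Gal(\Qb/vF)$. On a small open subgroup, $\det V_v=\Qb_\ell(-1)$ and
\begin{equation}\label{etale}
M^B(\pi)\otimes_\E\Qb_\ell\cong\bigotimes_{v\in\delta}V_v .
\end{equation}
See \cite{BL,Ca,Re} for the semisimplification and \cite{Ne} for semisimplicity.

The space $\Ta M(\pi)$ consists of the Tate classes in \eqref{etale}. The space $\Hdg M(\pi)$ consists of the vectors of $M(\pi)$ that have type $(\frac d2,\frac d2)$ for every $\sigma$. Thus $\Hdg M(\pi)\otimes\pi_f$ is the $\pi$-part of the $\E$-span of the rational Hodge classes.

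\subsection{Central values}
We quote three results.

\begin{theorem}[\cite{Sh,Hi}; see also \cite{RT}]\label{algebraicity}
Let $\Pi$ be a form over a number field $k$. For each sign vector $\eta$ there is a nowhere vanishing family $p^\eta(\Pi)$ with the following property. For every $\chi$ of sign $\eta$, either $L(\Pi\otimes\chi)=0$ or
\[
L(\Pi\otimes\chi)\sim G(\chi)\,p^\eta(\Pi).
\]
For $k=F$ one can take $p^\epsilon(\pi)=c^\epsilon$, and for all $\epsilon$
\begin{equation}\label{Q}
c^\epsilon c^{-\epsilon}\sim Q:=(i\ppi)^{-d}\,G(\omega)\,L(1,\pi,\Ad).
\end{equation}
\end{theorem}

\begin{theorem}[{\cite[Theorems A and B]{FH}}]\label{FH}
Let $\Pi$ be a cuspidal representation of $\GL_2$ over a number field. Consider the quadratic characters with prescribed components at finitely many places. If $\Pi$ is self-dual, assume that one of the corresponding twists has root number $+1$. Then infinitely many of these twists have nonzero central value.
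\end{theorem}

We may first twist $\pi$ so that its central character has order $>2$. Hence for each $\epsilon$ there is a character $\psi$ of sign $\epsilon$ such that $L(\pi\otimes\psi)\neq0$ and $\pi\otimes\psi$ is not self-dual.

\begin{theorem}[\cite{Tu,Sa,Wa}; see {\cite[Chapter 1]{YZZ}}]\label{Wald}
Let $K/F$ be a quadratic extension and $\chi$ a character of $K$ with $\chi|_F=\omega^{-1}$. Let $\Sigma$ be the set of places where $\Hom_{K_v^\times}(\pi_v\otimes\chi_v,\C)=0$.
\begin{itemize}
\item[(i)] A place $v$ lies in $\Sigma$ if and only if $\varepsilon(\frac12,\pi_v\times\Ind\chi_v)\neq(\det\Ind\chi_v)(-1)$. This never happens if $K_v$ is split or $\pi_v$ is a principal series. The root number of $\pi_K\otimes\chi$ is $(-1)^{|\Sigma|}$.
\item[(ii)] Suppose that $|\Sigma|$ is even. Let $B\supset K$ be the quaternion algebra ramified at $\Sigma$, and let $T$ be the torus $K^\times/F^\times$. Then the local integrals of matrix coefficients of $\pi^B_v$ against $\chi_v$ do not vanish identically. For $\varphi\in\pi^B$, $\varphi^\vee\in\pi^{B,\vee}$ and a large finite set $S$,
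\begin{multline*}
\int_{[T]}\varphi\chi\,dt\int_{[T]}\varphi^\vee\chi^{-1}dt\\
=r\,\vol([T])\,\frac{\zeta^S_F(2)\,L^S(\frac12,\pi_K\otimes\chi)}{L^S(1,\pi,\Ad)\,L^S(1,\kappa_K)}\int_{T(F_S)}(t\varphi,\varphi^\vee)\,\chi(t)\,dt .
\end{multline*}
Here $r$ is a fixed power of $2$, and $(\,,)$ is the bilinear Petersson pairing for the Tamagawa measure. The measure $dt$ gives $T(\OO_v)$ volume one for $v\notin S$.
\end{itemize}
\end{theorem}

\section{Tate classes and proof of Theorem~\ref{main}}

We first reduce to the spaces $M(\pi)$ and find their Tate classes. We then deduce Theorem~\ref{main} from Theorem~\ref{single}.

At neat level the boundary divisors of $\tX_U$ are smooth projective toric varieties. So the kernel of restriction to $X_U$ is spanned by algebraic cycles. The image is the lowest weight part of $H^*(X_U)$. It is the sum of the cuspidal cohomology and the span of the monomials in the Chern classes of the $d$ basic automorphic line bundles on the components \cite[Chapter III]{Fr}. Cuspidal classes lift canonically to compact support. Therefore
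\begin{equation}\label{decomp}
H^*(\tX_U,\E)=\mathcal E\oplus\bigoplus_\pi M(\pi)\otimes\pi_f^U ,
\end{equation}
compatibly with Hodge structures and Galois actions, where $\mathcal E$ is spanned by algebraic cycles.

Let $\pi$ be a form without CM. Call $v,w\in I$ equivalent if $V_v\cong V_w$ on an open subgroup. This relation is invariant under $\Gal(\Qb/\Q)$. So there is a subfield $F_0=F_0(\pi)$ such that $v$ and $w$ are equivalent exactly when they agree on $F_0$. Put $m(\pi)=[F:F_0]$.

By Goursat's lemma, the derived group of the connected monodromy group of $\bigoplus V_v$ has one factor $\SL_2$ for each class. Hence
\begin{equation}\label{tatecount}
\Ta M(\pi)=0\ \text{ if $m(\pi)$ is odd},\qquad \dim\Ta M(\pi)=1\ \text{ if $m(\pi)=2$}.
\end{equation}
For $g\in\Gal(\Qb/F_0)$, a unique element of $\PGL(V)$ intertwines $V$ with its $g$-conjugate on an open subgroup. These elements extend the projectivization of $V$ to $\Gal(\Qb/F_0)$.

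\begin{lemma}\label{notQ}
If \emph{(U)} holds, $\pi_f^U\neq0$ and $\pi$ is not CM, then $F_0(\pi)\neq\Q$.
\end{lemma}
\begin{proof}
Suppose that $F_0=\Q$, and first take $\ell=7$. Then $\Ad V$ extends to an irreducible three-dimensional representation $W$ of $\Gal(\Qb/\Q)$.

Let $p$ be a prime and $w\mid p$ a place as in (U). Then $\pi_w$ is a twist of an unramified representation, and the inertia group at $w$ is the whole inertia group at $p$. So $W$ is unramified outside $7$. At $7$ it is crystalline with Hodge--Tate weights $-1,0,1$. Fontaine \cite{Fo} proved that a $7$-adic representation of $\Gal(\Qb/\Q)$ which is unramified outside $7$ and crystalline with weights in $[0,3]$ has only powers of the cyclotomic character as constituents. Applied to a Tate twist of $W$, this is a contradiction.

It remains to see that the equivalence relation on $I$ does not depend on $\ell$ or on the embedding of $\E$. For $v\neq w$, the representations $\Ad V_v\oplus\Ad V_w$ form a compatible system. Its monodromy group has rank $1$ if $v$ and $w$ are equivalent, and rank $2$ otherwise. This rank is the dimension of the Zariski closure of the set of characteristic polynomials of Frobenius elements, so it is the same throughout the system.
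\end{proof}

The next lemma is the argument of \cite{HLR}; compare \cite{GH}.

\begin{lemma}\label{HZ}
If $\pi$ is not CM and $m(\pi)=2$, there is a nonzero $\xi\in M(\pi)$ such that $\xi\otimes\pi_f$ consists of algebraic classes.
\end{lemma}
\begin{proof}
By Tate's theorem the projective representation of $\Gal(\Qb/F_0)$ has a lift. After a twist, its determinant is a finite order twist of $\Qb_\ell(-1)$. So a finite order twist of $\pi$ is Galois invariant, and is the base change of some $\pi_0$, with central character $\omega_0$.

Choose a character $\nu$ of $F$ with $\nu|_{F_0}=(\omega_0\kappa_{F/F_0})^{-1}$. Fix $\sigma$, and put $\pi'=(\pi_0)_F\otimes\nu$. The partial Asai $L$-function of $\pi'$ is
\[
\zeta^S_{F_0}(s)\,L^S(s,\Ad\pi_0\otimes\kappa_{F/F_0}),
\]
which has a pole at $s=1$. By \cite{Fl}, $\pi'$ has a nonzero period over $\GL_2$ of $F_0$.

At a real place of $F_0$, the invariant functional is the duality pairing of the weight two discrete series with itself. It is nonzero on the vector of weight $(2,-2)$. Hence a cuspidal form of type $(\frac d2,\frac d2)$ has nonzero integral over a Hilbert modular subvariety attached to $F_0$. The form is rapidly decreasing, so this subvariety has a nonzero class in the $\pi'^\vee$-part \cite{Bo}.

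Multiplication by a locally constant function preserves algebraic classes and moves this class to the $\pi$-part. The Hecke operators then give the lemma.
\end{proof}

\begin{lemma}\label{noCM}
Let $\pi$ be a CM form with $\pi_f^U\neq0$. Under the hypotheses of Theorem~\ref{main}(2), $\Ta M(\pi)=0$. Under those of Theorem~\ref{main}(3), no such $\pi$ exists.
\end{lemma}
\begin{proof}
Let $K/F$ be the CM extension, so that $\pi\cong\pi\otimes\kappa_K$. If $\pi_w$ is a twist of an unramified or Steinberg representation, this forces $K/F$ to be unramified at $w$. In case (3), $\kappa_K$ would be totally odd and unramified at all finite places. That is incompatible with a unit of norm $-1$.

Now consider case (2), and let $\Phi$ be the CM type of $\pi$. On an open subgroup, \eqref{etale} is a sum of characters indexed by the CM types $\Psi$ of $K$. The character of $\Psi$ has Hodge--Tate weights $|g\Psi\cap\Phi|$, for $g\in\Gal(\Qb/\Q)$. If it gives a Tate class, then all conjugates of $[\Psi]-[\overline\Psi]$ are orthogonal to $[\Phi]-[\overline\Phi]$. So the representation $\Ind_F^\Q\kappa_K$, in which these vectors lie, is reducible.

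This representation has a basis $e_1,\dots,e_d$ that is permuted up to signs. Being reducible, it commutes with a nonzero matrix $(a_{uv})$ with zero diagonal. By $2$-transitivity we may assume that all other entries are $\pm1$. The products $a_{uv}a_{vu}$ and $a_{uv}a_{vw}a_{wu}$ are unaffected by changes of sign in the basis. By $3$-transitivity they do not depend on the distinct indices $u,v,w$.

Change signs so that $a_{1v}=1$ for $v\neq1$. Then $a_{v1}=b$ and $a_{vw}=c$ are constant for distinct $v,w\neq1$, and $b=c^2=1$. After replacing $e_1$ by $ce_1$, all entries off the diagonal equal $c$. So $\sum e_v$ spans an eigenspace, which is a Galois stable line.

By Frobenius reciprocity, $K=Fk$ for a quadratic field $k$. Take a prime ramified in $k$, and a place $w$ above it as in (U). Then $K/F$ is ramified at $w$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
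Part (1) follows from \eqref{decomp} and Theorem~\ref{single}(1). For odd $d$ the spaces $M(\pi)$ have odd weight and play no role.

In Part (2), the only subfields of $F$ are $\Q$ and $F$. By Lemma~\ref{notQ}, $m(\pi)=1$ for every form of level $U$ without CM. By \eqref{tatecount} and Lemma~\ref{noCM}, all Tate classes lie in $\mathcal E$. This proves the Tate conjecture, and Part (1) gives the Hodge conjecture.

In Part (3) there are no CM forms, and $m(\pi)$ is odd or equal to $2$. The Tate conjecture follows from \eqref{tatecount} and Lemma~\ref{HZ}. Part (1) applies again.

In Part (4), every $\pi$ in \eqref{decomp} is without CM and has $m(\pi)=1$. Each $\pi_w$ is a twist of an unramified or Steinberg representation, so $\omega_w(-1)=1$. By Theorem~\ref{single}(2), each $M(\pi)$ is irreducible under the Hodge group. It contains the type $(d,0)$. So every nonzero Hodge substructure of the cuspidal cohomology contains this type. A Hodge substructure with only types $p,q\geq1$ therefore lies in $\mathcal E$ and is spanned by algebraic cycles.
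\end{proof}

\section{The period pairing with toric cycles}

\begin{proposition}\label{toric}
Let $K/F$ be a quadratic extension that is real exactly above a nonempty set $\delta\subset I$. Let $\chi$ be a character of $K$ with $\chi|_F=\omega^{-1}$, having sign $\eta_v$ at both places above each $v\in\delta$. Suppose that $L(\pi_K\otimes\chi)\neq0$. Then the algebra $B$ of Theorem~\ref{Wald} has $\delta$ as its set of split real places, and
\[
\frac{c_B^\eta}{c_B^{-\eta}}\sim\frac{L(\pi_K\otimes\chi)}{G(\kappa_K\omega^{-1})\,Q}.
\]
\end{proposition}
\begin{proof}
The root number is $+1$, so $B$ exists. The places of $\delta$ split in $K$ and are not in $\Sigma$. At the other real places $\chi_v$ is trivial, and the weight two discrete series has no vector of weight zero. So these places are in $\Sigma$.

Put $n=|\delta|$. On $T(F_v)$ take the measure $d^\times y$ for $v\in\delta$, and the measure of mass one at the other real places. Give compact open subgroups of $T(\A_f)$ rational volume. Identify $B_v$ with $M_2(\R)$ for $v\in\delta$ so that $K_v$ is diagonal. The orbit of $T(\A)$ through the point $i$ is then a finite union of compact $n$-tori at each level. Weighted by $\chi$, it is a homology class with coefficients in $\E$.

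Choose pure tensors $x\in\pi_f^B$ and $x^\vee\in\pi_f^{B,\vee}$ over $\E$ whose local integrals are nonzero. Let $\varphi_\sigma$ be the automorphic function of the holomorphic form $\Omega_\sigma(x)$. Put $\varphi^\eta_\sigma=\sum_J\eta(J)w_J\varphi_\sigma$, where $w_v$ acts as right translation by $\mathrm{diag}(-1,1)$. Define $\varphi_\sigma^{\vee,\eta}$ in the same way.

On the orbit, $\Omega^\eta_\sigma(x)$ restricts to $i^n\varphi^\eta_\sigma\,d^\times y$. By \eqref{defperiod}, its integral over the cycle is $c^\eta_{B,\sigma}\,\sigma(a)$ for some $a\in\E$. So the left side of Waldspurger's formula for $\varphi^\eta$ and $\varphi^{\vee,\eta}$ is either zero or equivalent to $c_B^\eta(\pi)c_B^\eta(\pi^\vee)$.

We now evaluate the right side. Write $D=|\N_{F/\Q}\,\mathrm{disc}(K/F)|$.
\begin{itemize}
\item[(a)] The hyperbolic volume of $X^B$ at a finite level lies in $\ppi^n\Q^\times$. So the Petersson pairing on vectors with our archimedean components is $b$ times the canonical pairing of $\pi^B_f$ and $\pi_f^{B,\vee}$. By \eqref{duality},
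\[
b\sim(i\ppi)^{-n}\langle\Omega,w_\delta\Omega^\vee\rangle\sim(i\ppi)^{-n}c_B^{-\eta}(\pi)\,c_B^\eta(\pi^\vee).
\]
\item[(b)] At $v\in\delta$ the integral of the normalized matrix coefficient is $2\int_0^\infty4y(1+y)^{-2}d^\times y=8$. At the other real places it is $1$.
\item[(c)] At a finite place the integral is a finite sum plus finitely many convergent geometric series, or derivatives of such series, with terms in $\E$. So it is equivalent to $1$. The same holds for each Euler factor at $S$.
\item[(d)] By the class number formula and the Siegel--Klingen theorem,
\[
\frac{\vol([T])}{L(1,\kappa_K)}\in\ppi^{n-d}\sqrt{D_FD}\;\Q^\times,\qquad \zeta_F(2)\in\ppi^{2d}\sqrt{D_F}\;\Q^\times .
\]
\end{itemize}
The right side is therefore nonzero. Cancelling $c_B^\eta(\pi^\vee)$, we get
\[
\frac{c_B^\eta}{c_B^{-\eta}}\sim i^n\ppi^d\sqrt D\;\frac{L(\pi_K\otimes\chi)}{L(1,\pi,\Ad)}.
\]
Finally $G(\kappa_K)$ is a constant family with square $(-1)^{d-n}D$. So $i^n\sqrt D\sim i^d/G(\kappa_K)$, and the result follows from \eqref{gauss} and \eqref{Q}.
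\end{proof}

\section{Nonvanishing periods}\label{nonvan}

In this section and the next, $\pi$ is not CM. In particular all its quadratic base changes are cuspidal.

\subsection{Local data}
Let $S_0$ consist of the finite places where $\pi$ ramifies, together with one further finite place $w_0$. For $w\in S_0$ we fix a quadratic \'etale algebra $K_w$ and a character $\chi_w$ of $K_w^\times$ with $\chi_w^2=\omega_w^{-1}\circ\N$, as follows.
\begin{itemize}
\item[(i)] If $\omega_w(-1)=1$, write $\omega_w=\mu_w^{-2}$ and put $\chi_w=\mu_w\circ\N$. Take $K_w$ split if $w\neq w_0$, and a field if $w=w_0$.
\item[(ii)] If $\omega_w(-1)=-1$, take any quadratic field extension $K_w$. Then $\omega_w^{-1}\circ\N$ is trivial on $-1$, and we let $\chi_w$ be a square root of it.
\end{itemize}
Put $\rho_w=\Ind\chi_w$ and
\[
R=\{w\in S_0:\ \varepsilon(\tfrac12,\pi_w\times\rho_w)\neq\det\rho_w(-1)\}.
\]
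By Theorem~\ref{Wald}(i), $R$ contains no place of type (i).

Call a nonempty subset $\delta\subset I$ \emph{admissible} if $|R|+d-|\delta|$ is even. For such $\delta$, let $B_\delta$ be the quaternion algebra ramified at $R\cup(I\setminus\delta)$. We will see that $\pi$ transfers to it, and we write $c_\delta^\eta$ for its periods. A quadratic extension $K/F$ is \emph{adapted} to $\delta$ if it is real exactly above $\delta$ and has the completions $K_w$ for $w\in S_0$. A vector $\eta\in\{\pm1\}^\delta$ then defines a sign vector for $K$.

\subsection{Changing the quadratic field}

\begin{proposition}\label{change}
Let $\delta$ be admissible and let $K$ be any extension adapted to $\delta$. Then, for every $\eta\in\{\pm1\}^\delta$,
\[
p^\eta(\pi_K)\sim G(\kappa_K)\,Q\,\frac{c_\delta^\eta}{c_\delta^{-\eta}}.
\]
\end{proposition}
\begin{proof}
The obstruction to a square root of $\omega^{-1}\circ\N$ lies in $H^2(K,\Z/2)=\mathrm{Br}(K)[2]$. It vanishes at every place, so it vanishes. After multiplying by a quadratic character, we obtain a square root $\chi$ with sign $\eta$ and with components $\chi_w$ for $w\in S_0$.

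Put $\rho=\Ind_K^F\chi$ and $\kappa'=\omega\det\rho=\omega\,\chi|_F\,\kappa_K$. Then $\kappa'^2=1$, and $\kappa'$ is nontrivial at $w_0$. We have both $\rho^\vee\cong\rho\otimes\omega$ and $\rho^\vee\cong\rho\otimes\det\rho^{-1}$. So $\rho\otimes\kappa'\cong\rho$. If $K'$ is the field of $\kappa'$, it follows that
\[
\rho\cong\Ind_{K'}^F\chi'
\]
for some $\chi'$. Comparing determinants gives $\chi'|_F=\omega^{-1}$.

Complex conjugation acts on $\rho$ by the scalar $\eta_v$ for $v\in\delta$, and with determinant $-1$ for $v\notin\delta$. So $K'$ is real exactly above $\delta$, and $\chi'$ has sign $\eta$. By Theorem~\ref{Wald}(i), the set $\Sigma$ of the pair $(K',\chi')$ is $R\cup(I\setminus\delta)$. It has even cardinality. Thus
\[
L(s,\pi_K\otimes\chi)=L(s,\pi\times\rho)=L(s,\pi_{K'}\otimes\chi')
\]
has root number $+1$.

The form $\pi_K\otimes\chi$ has trivial central character. Apply Theorem~\ref{FH} to it over $K$, using quadratic characters that are trivial above $S_0\cup I$. This lets us assume that $L(\pi_K\otimes\chi)\neq0$. The twist may change $K'$, but everything said above remains true.

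By Theorem~\ref{algebraicity} over $K$, this central value is equivalent to $G(\chi|_F)\,p^\eta(\pi_K)$. By Proposition~\ref{toric} for $K'$, it is equivalent to
\[
G(\kappa'\omega^{-1})\,Q\,c_\delta^\eta/c_\delta^{-\eta}.
\]
Since $\kappa'\omega^{-1}=\chi|_F\,\kappa_K$, the proposition follows.
\end{proof}

The right side depends on $K$ only through its Gauss sum. We can therefore choose $K$ \emph{after} choosing a twist of $\pi$.

\begin{corollary}\label{ratio}
Let $\delta$ be admissible. For all $\eta\in\{\pm1\}^\delta$ and $\epsilon\in\{\pm1\}^{I\setminus\delta}$,
\begin{equation}\label{key}
\frac{c_\delta^\eta}{c_\delta^{-\eta}}\sim\frac{c^{(\eta,\epsilon)}c^{(\eta,-\epsilon)}}{Q}\sim\frac{c^{(\eta,\epsilon)}}{c^{(-\eta,\epsilon)}}.
\end{equation}
If $I$ is admissible and $K$ is adapted to $I$, then for all $\eta\in\{\pm1\}^I$
\begin{equation}\label{bc}
p^\eta(\pi_K)\sim G(\kappa_K)\,(c^\eta)^2.
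\end{equation}
\end{corollary}
\begin{proof}
Choose $\psi$ of sign $(\eta,\epsilon)$ such that $L(\pi\otimes\psi)\neq0$ and $\pi\otimes\psi$ is not self-dual. By Theorem~\ref{FH}, there is $K$ adapted to $\delta$ with $L(\pi\otimes\psi\kappa_K)\neq0$. The character $\psi\kappa_K$ has sign $(\eta,-\epsilon)$. Apply Theorem~\ref{algebraicity} to both sides of
\[
L(\pi_K\otimes\psi\circ\N)=L(\pi\otimes\psi)\,L(\pi\otimes\psi\kappa_K).
\]
Since $G(\psi\circ\N)\sim G(\psi)^2$, this gives $p^\eta(\pi_K)\sim G(\kappa_K)\,c^{(\eta,\epsilon)}c^{(\eta,-\epsilon)}$.

Proposition~\ref{change} now gives the first relation in \eqref{key}, and \eqref{Q} gives the second. Substituting \eqref{key} back into Proposition~\ref{change} gives \eqref{bc}.
\end{proof}

\section{Hodge classes I: forms without CM}

We keep the notation of Section~\ref{nonvan}, and assume that $d$ is even or that $\omega_w(-1)=1$ for all $w$. There are two cases.
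\begin{itemize}
\item[(A)] The admissible sets are those of odd size.
\item[(B)] The admissible sets are the nonempty sets of even size.
\end{itemize}
If $d$ is odd, then $R$ is empty and we are in Case (A). So in Case (B), $d$ is even and at least $4$.

\subsection{The tensor decomposition}

\begin{lemma}\label{factor}
There are nowhere vanishing families $c_0$ and $t_v$, for $v\in I$, with
\[
c^\epsilon\sim c_0\prod_{v:\,\epsilon_v=1}t_v\qquad\text{for all }\epsilon.
\]
\end{lemma}
\begin{proof}
We must show that the effect on $c^\epsilon$ of changing the sign at $v$ is independent of the other signs. In Case (A) this is \eqref{key} for $\delta=\{v\}$. In Case (B), apply \eqref{key} to $\delta=I\setminus\{v,w\}$. It gives $c^{(\eta,+,+)}c^{(\eta,-,-)}\sim c^{(\eta,+,-)}c^{(\eta,-,+)}$. So the effect is independent of the sign at each $w\neq v$.
\end{proof}

By a \emph{graded space} we mean a finite-dimensional $\E$-space $H$ with a $\Z$-grading of $H\otimes_\sigma\C$ for every $\sigma$. Morphisms are $\E$-linear maps that preserve all the gradings. Let $\mathcal G(H)$ be the smallest algebraic subgroup of $\GL(H)$ over $\E$ whose extension along each $\sigma$ contains the grading cocharacter. It is connected.

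Grade $M(\pi)$ by $p-q$. The group $\mathcal G$ of the whole cuspidal cohomology at a given level is stable under $\Gal(\E/\Q)$, so it is the Hodge group. Hence $\mathcal G(M(\pi))$ is the image of the Hodge group. It is reductive because the Hodge structure is polarizable, and its invariants are $\Hdg M(\pi)$.

Let $H_v=\E e^+\oplus\E e^-$, graded so that $t_{v,\sigma}e^+\pm e^-$ has degree $\pm1$. Its grading operator is
\begin{equation}\label{J}
\begin{pmatrix}0&t_{v,\sigma}\\ t_{v,\sigma}^{-1}&0\end{pmatrix}.
\end{equation}
The involution $w_v=\mathrm{diag}(1,-1)$ reverses the degrees. By \eqref{defperiod}, $2^d\Omega=\sum_\epsilon c^\epsilon e^\epsilon$. So Lemma~\ref{factor}, after rescaling the $e^\epsilon$ by elements of $\E^\times$, gives an isomorphism of graded spaces
\begin{equation}\label{tensor}
M(\pi)\cong\bigotimes_{v\in I}H_v .
\end{equation}
The group $\mathcal G=\mathcal G(\bigoplus H_v)\subset\SL_2^I$ is isogenous to $\mathcal G(M(\pi))$. It is therefore connected and reductive.

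\subsection{Divisors on auxiliary surfaces}

\begin{lemma}\label{divisor}
Let $v,w\in I$, and assume that $v\neq w$ in Case \emph{(B)}. Then $t_vt_w^{s}\sim1$ for at most one $s\in\{\pm1\}$. If it holds for some $s$, then $V_v\cong V_w$ on an open subgroup.
\end{lemma}
\begin{proof}
In Case (B), let $Y$ be the Shimura surface of $B_{\{v,w\}}$. In Case (A), let $Y$ be the product of the Shimura curves of $B_{\{v\}}$ and $B_{\{w\}}$. Each of these algebras ramifies at some real place. So $Y$ is smooth and projective at small level.

Let $M'\subset H^2(Y,\E)$ be a copy of $M^{B_{\{v,w\}}}(\pi)$, respectively of $M^{B_{\{v\}}}(\pi)\otimes M^{B_{\{w\}}}(\pi)$. It has two involutions $w',w''$, eigenvectors $e^\eta$ and periods $c'^\eta$ as in \eqref{defperiod}. For $\eta=(1,s)$, relation \eqref{key} gives
\[
c'^\eta/c'^{-\eta}\sim t_vt_w^s .
\]
For every $\sigma$, the class
\[
c'^\eta_\sigma e^\eta-c'^{-\eta}_\sigma e^{-\eta}=\Omega^\eta_\sigma-\Omega_\sigma^{-\eta}=2(w'\Omega_\sigma+s\,w''\Omega_\sigma)
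\]
has type $(1,1)$. If $t_vt_w^s\sim1$, there is thus $a\in\E^\times$ such that $ae^\eta-e^{-\eta}$ has type $(1,1)$ for every $\sigma$. By the theorem of Lefschetz it is an $\E$-combination of divisors, hence a Tate class. The classes obtained from $s=1$ and $s=-1$ are linearly independent.

By \eqref{etale}, the Galois representation on $M'$ is $V_v\otimes V_w$ on an open subgroup. Its Tate classes are the maps $V_v\to V_w$ that commute with an open subgroup. Schur's lemma gives both assertions.
\end{proof}

\begin{lemma}\label{onto}
The group $\mathcal G$ maps onto $\SL(H_v)$ for every $v$.
\end{lemma}
\begin{proof}
The image is connected, reductive and nontrivial. If it is not $\SL_2$, it is a one-dimensional torus. Then every matrix \eqref{J} is proportional to the image under $\sigma$ of one matrix over $\E$. So $t_v^2\sim1$.

In Case (A) this contradicts Lemma~\ref{divisor} with $w=v$.

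In Case (B) the set $I$ is admissible. Choose $K$ adapted to $I$. It is totally real of even degree, so Lemmas~\ref{factor} and~\ref{divisor} apply to $\pi_K$. Let $v',v''$ be the places above $v$, with families $t_{v'},t_{v''}$. Changing the sign at $v$ in \eqref{bc} gives
\[
t_{v'}t_{v''}\sim t_v^2\sim1 .
\]
Let $\tau$ generate $\Gal(K/F)$. For every character $\nu$ of $K$ we have $L(\pi_K\otimes\nu^\tau)=L(\pi_K\otimes\nu)$ and $G(\nu^\tau)\sim G(\nu)$. So $\tau$ permutes the sign vectors without changing the periods, and $t_{v'}t_{v''}^{-1}\sim1$. These two relations contradict Lemma~\ref{divisor} for $\pi_K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{single} for forms without CM]
Partition $I$ into classes $I_1,\dots,I_r$ according to the isomorphism class of $H_v$, and pick $v_j\in I_j$. By Lemma~\ref{onto} and Goursat's lemma for $\mathfrak{sl}_2$,
\[
\mathcal G\cong\prod_{j=1}^r\SL(H_{v_j}).
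\]

Suppose that $\phi:H_v\to H_w$ is an isomorphism, with $v\neq w$. It is unique up to a scalar by Lemma~\ref{onto}. Composing it on both sides with the degree-reversing involutions gives another isomorphism, which must be $\pm\phi$. So $\phi$ is diagonal or antidiagonal in the bases $e^\pm$. By \eqref{J}, $t_v\sim t_w$ or $t_v\sim t_w^{-1}$. Lemma~\ref{divisor} shows that $V_v\cong V_w$ on an open subgroup.

Under the hypothesis of Part (2), each $I_j$ is therefore a single place. Then $\mathcal G=\SL_2^I$, and it acts irreducibly on \eqref{tensor}.

In general we have, on an open subgroup,
\[
M(\pi)\cong\bigotimes_jH_{v_j}^{\otimes|I_j|},\qquad M(\pi)\otimes_\E\Qb_\ell\cong\bigotimes_jV_{v_j}^{\otimes|I_j|}.
\]
The Hodge classes are the invariants of $\SL_2^r$ in the first space. The invariants of $\prod_j\SL(V_{v_j})$ in the second space have the same dimension. They are Tate classes, because $\det V_{v_j}=\Qb_\ell(-1)$. This proves Part (1).
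\end{proof}

\section{Hodge classes II: CM forms}

\begin{proof}[Proof of Theorem~\ref{single}(1) for CM forms]
The form $\pi$ is induced from an algebraic Hecke character of weight one of a CM extension $K/F$. The motive of this character, with coefficients in $\E$, is a summand of $H^1$ of a CM abelian variety. Let $\mathcal N$ be its restriction of scalars to $F$. It has rank two. For $v\in I$, let $\mathcal N_v$ be its Betti realization at $v$. The corresponding $\ell$-adic realization is $V_v$.

Complex conjugation splits $\mathcal N_v$ into two lines over $\E$. Let $u_v$ be the ratio of the two coordinates of a holomorphic class with respect to bases of these lines. Then $\mathcal N_v$ is the graded space \eqref{J} with $u_v$ in place of $t_v$. Exchanging the two lines inverts $u_v$ and does not change the isomorphism class.

Deligne's period for the twist of $\mathcal N$ by a character $\psi$ is $G(\psi)$, times a factor independent of $\psi$, times a product of periods at the real places \cite{Yo}. The factor at $v$ depends only on $\psi_v(-1)$, and its two values have ratio $u_v^{\pm1}$. Blasius \cite{Bl} proved Deligne's conjecture for algebraic Hecke characters of CM fields: a nonzero critical value is equivalent to Deligne's period.

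There is a nonvanishing twist of every sign. So Theorem~\ref{algebraicity} gives, after ordering the two lines at each $v$ suitably,
\[
c^\epsilon\sim c_0\prod_{v:\,\epsilon_v=1}u_v .
\]
As in \eqref{tensor}, it follows that $M(\pi)\cong\bigotimes_v\mathcal N_v$ as graded spaces.

The right side is a summand, cut out by algebraic correspondences, of the cohomology of a CM abelian variety. Its Hodge classes are therefore Tate classes \cite{Po}. Its $\ell$-adic realization is $\bigotimes_vV_v$. By \eqref{etale}, $\dim\Hdg M(\pi)\leq\dim\Ta M(\pi)$.
\end{proof}

\end{document}
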